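\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}
\def\calA{\mathscr A}\def\calD{\mathscr D}\def\calE{\mathscr E}
\def\calI{\mathscr I}\def\calK{\mathscr K}\def\calL{\mathscr L}
\def\calR{\mathscr R}\def\calT{\mathscr T}\def\calW{\mathscr W}
\def\G{\mathsf G}\def\GC{\mathsf{GC}}
\def\Diff{\mathrm{Diff}}\def\Homeo{\mathrm{Homeo}}\def\Emb{\mathrm{Emb}}
\def\Int{\mathrm{Int}\,}\def\tr{\mathrm{tr}}\def\Fr{\mathrm{Fr}}
\def\bC{\overline C}\def\bS{\overline S}\def\ve{\varepsilon}

\title[Exotic families of aspherical 4-manifolds]{Exotic elements of the
rational homotopy groups of diffeomorphism groups of aspherical 4-manifolds}
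\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Watanabe proved that Kontsevich's characteristic classes map the $k$-th rational
homotopy group of $B\Diff(D^4,\partial)$ onto the space $\calA_k$ of trivalent
graphs. We extend this theorem from the disk to every compact oriented aspherical
4-manifold $M$, with no condition on the fundamental group: the topologically
trivial smooth $M$-bundles over $S^n$ span a space that maps onto
$\bigoplus_{i\le 3}H_i(M)\otimes\calA_{n-i}$. We also show that the extension to
all 4-manifolds is false. Watanabe's classes vanish rationally when the values of
the equivariant intersection form span the group ring, for instance after one
connected sum with $S^2\times S^2$ or $\pm\mathbb CP^2$.
\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

The first exotic families of diffeomorphisms of the 4-disk were found by means of
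graphs. Let $\calA_k$ be the real vector space spanned by connected trivalent
graphs with $2k$ vertices, oriented by an ordering of the edges, modulo the IHX
relation. Put $\calA_k=0$ for $k\le0$. For each such graph $\Gamma$ without loops
or multiple edges, Watanabe \cite{Wa18,Wa21} constructed a class
$\Psi(\Gamma)\in\pi_kB\Diff(D^4,\partial)\otimes\Q$. He proved that Kontsevich's
characteristic class \cite{Kon}
\[ Z_k:\pi_kB\Diff(D^4,\partial)\otimes\R\to\calA_k \]
takes $\Psi(\Gamma)$ to $\pm[\Gamma]$, and hence is onto. For $1\le k\le 9$ the
space $\calA_k$ is one-dimensional if $k=2,5,9$ and zero otherwise
(see \cite[\S2.1]{Wa18}).

An embedding $D^4\subset M$ carries these classes to any 4-manifold $M$, where they
are topologically trivial by the Alexander trick. Do they remain smoothly
nontrivial? Kontsevich's integrals do not answer this, since they are defined only
for fibers with the homology of a disk or a sphere. The main result of this paper
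gives a positive answer for all aspherical manifolds, together with further classes
indexed by their homology.

\begin{Thm}[Proof in \S\ref{ss:mainproof}]\label{thm:main}
Let $M$ be a compact connected oriented smooth 4-manifold, possibly with boundary,
whose universal cover is contractible. For every $n\ge2$ there is a linear map
\[ Z^M_n:\pi_nB\Diff(M,\partial)\otimes\R\to
   \bigoplus_{i=0}^3H_i(M;\R)\otimes\calA_{n-i} \]
with the following properties.
\begin{enumerate}
\item $Z_n^M$ is onto, even when restricted to the kernel of
\[ \pi_nB\Diff(M,\partial)\otimes\R\to\pi_nB\Homeo(M,\partial)\otimes\R. \]
\item On classes coming from an orientation preserving embedding $D^4\subset M$,
the map $Z_n^M$ equals $[\mathrm{pt}]\otimes Z_n$.
\end{enumerate}
\end{Thm}

For $M=D^4$ this is Watanabe's theorem, which we use in the proof. One would like
to remove the hypothesis on $M$ altogether. This is not possible.

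\begin{Thm}[Proof in \S\ref{s:vanishing}]\label{thm:vanishing}
Let $M$ be a compact connected oriented smooth 4-manifold such that the values of
the equivariant intersection form
$\lambda_M:\pi_2M\times\pi_2M\to\Z[\pi_1M]$ span $\Q[\pi_1M]$. If $\Gamma$ has no
cut vertex, then $\Psi(\Gamma)$ maps to zero in
$\pi_kB\Diff(M,\partial)\otimes\Q$.
\end{Thm}

Graphs without a cut vertex span $\calA_k$ (\cite{CGV}, \cite[Appendix~F]{Wi}). So
for $M$ as in Theorem~\ref{thm:vanishing}, no nonzero component of $Z_k$ extends to
$\pi_kB\Diff(M,\partial)$.

\begin{Rem}
The two theorems do not cover all 4-manifolds. For example, we do not decide the
case $T^4\#T^4$. For closed $M$ we do not know whether the summand
$H_4(M)\otimes\calA_{n-4}$ is realized. Since $\calA_1=0$, we say nothing about
mapping class groups. For exotic mapping classes of $S^4$ and of closed aspherical
4-manifolds, see \cite{KPT} and \cite{KLMM}.
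\end{Rem}

The closest earlier result is due to Lin and Xie \cite{LX}. They showed that
Kontsevich's classes depend only on a formal smooth structure, and deduced that the
map from the diffeomorphism group to the homeomorphism group of a compact orientable
4-manifold is never a rational equivalence. This leaves open whether injectivity or
surjectivity fails. Theorem~\ref{thm:main} shows that injectivity fails for every
oriented aspherical manifold. For hyperbolic manifolds, Budney and Gabai \cite{BG}
found nontrivial families of a different kind, which remain nontrivial
topologically. Botvinnik and Watanabe \cite{BW} extended the construction of disk
bundles to graphs of higher valence.

The difficulty in Theorem~\ref{thm:main} is that a closed aspherical manifold has no
propagator, while integrals over its universal cover need not converge. We use a
propagator of bounded range on the universal cover, which is not closed. Its
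integrals form a Maurer--Cartan element, as in the work of Cattaneo--Mn\"ev
\cite{CM} and Campos--Willwacher \cite{CW} on compact manifolds. The new point is
that contractibility of the universal cover lets us compute all deformations of this
element (Proposition~\ref{prop:assembly}). Theorem~\ref{thm:vanishing} rests on the
relation between commutators of loops of arcs and the intersection form, which is
due to Kosanovi\'c and Teichner \cite{KT}. We prove the form of it that we need.

\subsection{Some consequences of the theorems}

Let $M$ be as in Theorem~\ref{thm:main}. For example, $M$ may be a product of two
oriented surfaces of positive genus, or a closed oriented hyperbolic manifold.
\begin{enumerate}
\item The complete graph $K_4$ gives a smooth $M$-bundle over $S^2$ that is
topologically trivial and has infinite order in $\pi_2B\Diff(M,\partial)$.
\item For $j\ge1$, the kernel of $\pi_j\Diff(M,\partial)\to\pi_j\Homeo(M,\partial)$
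has rank at least $\sum_{i\le3}b_i(M)\dim\calA_{j+1-i}$. For $M=T^4$ it is infinite
for all $1\le j\le11$.
\item Let $X$ be a closed simply connected smooth 4-manifold, and let $\Gamma$ be a
graph without a cut vertex such that $[\Gamma]\neq0$. Then $\Psi(\Gamma)$ is
rationally nontrivial in $M\#X$ if and only if $b_2(X)=0$.
\item Watanabe's classes of graphs without a cut vertex vanish rationally in every
closed simply connected 4-manifold other than a homotopy sphere.
\end{enumerate}
For (3), note that $M\#X$ is aspherical if $b_2(X)=0$, and that otherwise some value
of $\lambda_{M\#X}$ is a nonzero integer. The latter observation also gives (4).

\subsection{Content of the paper}

\begin{enumerate}
\item[\bf\S\ref{s:classes}.] {\bf Characteristic classes for an aspherical fiber.}
We define the invariant.
\item[\bf\S\ref{s:cycles}.] {\bf Cycles associated to graphs and homology classes.}
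We insert disk bundles along cycles in $M$, and reduce Theorem~\ref{thm:main} to a
formula for their invariants.
\item[\bf\S\ref{s:computation}.] {\bf Computation of the invariant.}
We prove the formula by shrinking the disk to a point.
\item[\bf\S\ref{s:vanishing}.] {\bf Vanishing of the cycles.}
We prove Theorem~\ref{thm:vanishing}. This section is independent of
\S\ref{s:classes}--\S\ref{s:computation}.
\end{enumerate}

\subsection{Notations and conventions}

Homology has real coefficients unless stated otherwise, and $I=[0,1]$. Signs written
$\pm$ in algebraic formulas are given by the Koszul rule.

For a finite set $V$, we write $\bC_V(N)$ for the Fulton--MacPherson completion of
the space of injections $V\to N$ into a 4-manifold $N$, and we use the same notation
fiberwise. We write $\bS_A$ for the compactified space of injections $A\to\R^4$
modulo translations and dilations. The codimension one faces of $\bC_V(N)$ are
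indexed by the subsets $A\subset V$ with $|A|\ge2$. The face of $A$ is an
$\bS_A$-bundle over $\bC_{V/A}(N)$. For these spaces see \cite{AS,Kon,Wa21}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Characteristic classes for an aspherical fiber}\label{s:classes}

In this section $M$ is a closed connected oriented aspherical Riemannian 4-manifold,
with fundamental group $\pi$ and universal cover $N$. The group $\pi$ acts diagonally
on products. We call a subset \emph{bounded} if it is relatively compact modulo
$\pi$. In $N^V$ this means that it lies at finite distance from the small diagonal.

\subsection{Graphs}

Let $\Lambda(V)$ be the free graded commutative algebra on generators
$t_{ij}=t_{ji}$ of degree 3, where $i\neq j\in V$. Its monomials are the graphs $C$
on the vertex set $V$ without loops or multiple edges. All valences are allowed. Put
$q(C)=3|E(C)|-4|V|$. For $\emptyset\ne A\subset V$, let $C_A$ be the full subgraph
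on $A$. Let $C/A$ be the result of collapsing $C_A$ to a vertex, or zero if this
creates a multiple edge. There is an algebra map
\[ \Delta_A:\Lambda(V)\to\Lambda(V/A)\otimes\Lambda(A),\qquad
   C\mapsto\pm\, C/A\otimes C_A. \]

Let $\G$ be the graded space of families $w$ of linear forms on the $\Lambda(V)$,
$V\ne\emptyset$, that are invariant under bijections and vanish on disconnected
graphs. We say that $w$ has degree $q$ if it is supported on graphs with $q(C)=q$.
The commutator of $w\bullet w'=\sum_A(w\otimes w')\Delta_A$ is a Lie bracket. Let
$\mu$ take the value $\pm1$ on the connected graph with one edge and vanish on all
other graphs. The sign is fixed in Lemma~\ref{lem:system}. Then $[\mu,\mu]=0$, and
$\partial=[\mu,-]$ is a differential of degree $-1$. Up to an overall sign,
\begin{equation}\label{eq:partial}
 (\partial w)(C)=\sum_{ij\in E(C)}\pm\, w(C/\{i,j\})
   -\sum_{v\text{ univalent}}\pm\, w(C-v),
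\end{equation}
where a univalent vertex carries the sign of its edge. We also put
$\nabla w=w\circ\sum\partial/\partial t_{ij}$.

Let $\GC\subset\G$ consist of the elements supported on graphs with all valences at
least 3. This is Kontsevich's graph complex. We need two standard facts.
\begin{enumerate}
\item[(G1)] $\GC$ is preserved by $\partial$ and $\nabla$, and restriction
$\G\to\GC$ commutes with $\partial$. The homology of $\G/\GC$ is spanned by polygons
\cite[Proposition~3.4]{Wi}, so it lies in degrees $\le-3$.
\item[(G2)] Let $\tr_k(w)=\sum_\Gamma w(\Gamma)[\Gamma]/|\mathrm{Aut}\,\Gamma|
\in\calA_k$, where $\Gamma$ runs over the isomorphism classes of trivalent graphs
with $2k$ vertices. Then $\tr_k$ vanishes on $\partial\GC$ by the IHX relation. It
vanishes on $\nabla\GC$ because deleting an edge of a trivalent graph leaves a
bivalent vertex.
\end{enumerate}

We shall use two versions of the construction, indexed by $g\in\{3,\infty\}$. From
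now on we keep only the graphs whose components have first Betti number at most $g$.
Deleting an edge or collapsing a connected subgraph preserves this condition, and
(G1) and (G2) remain true. The version $g=3$ is used only for $n=2,3$, where
$\tr_2$ is the only nonzero map $\tr_k$ that occurs.

\subsection{Angular forms}

An oriented Euclidean vector bundle of rank 4 with a metric connection has a
canonical angular form $\eta$ on its sphere bundle \cite{Ch}. It is the Chern--Weil
image of an $SO_4$-equivariant 3-form on $S^3$. It has integral 1 on each fiber, it
is invariant under the antipodal map, and $d\eta$ is pulled back from the base. For a
graph $\gamma$ on $A$, let $\eta_\gamma$ be the form on the associated
$\bS_A$-bundle obtained by multiplying the pullbacks of $\eta$ over the edges.

\begin{Lem}\label{lem:hidden}
Let $|A|\ge3$. The fiber integral $\int_{\bS_A}\eta_\gamma$ vanishes if
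\begin{enumerate}
\item[(a)] the bundle and its connection are pulled back from $M$, or
\item[(b)] the first Betti number of $\gamma$ is at most $3$.
\end{enumerate}
\end{Lem}

\begin{proof}
We begin with Kontsevich's argument \cite{Kon}. If $\gamma$ has a vertex $v$ of
valence at most 1, then $\eta_\gamma$ is pulled back from a bundle with fiber
$\bS_{A-v}$ or $\bS_{A-v}\times S^3$. These have smaller dimension than $\bS_A$. If
$v$ is bivalent with neighbors $i,j$, consider the involution
$x_v\mapsto x_i+x_j-x_v$, defined off a null set. It preserves the orientation and
exchanges two odd factors of $\eta_\gamma$. In both cases the integral is zero.

Suppose that all valences are at least 3. The integral has degree
$q(\gamma)+5\ge|A|/2+5>4$, so it vanishes in case (a). In case (b) we must have
$\gamma=K_4$. The integral is then an invariant polynomial in the curvature of odd
form degree 7, and so it is zero.
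\end{proof}

\subsection{The algebra of integrands}

Use the tubular neighborhood $(x,v)\mapsto(\exp_x(-v),\exp_xv)$ of the diagonal of
$N^2$. Multiplying the angular form of $TN$ by a cutoff function of $|v|$ gives a
3-form $\kappa_M$ on $\bC_2(N)$ with bounded support. It is invariant under $\pi$
and under the exchange of the two points. Its differential is the pullback of a
smooth closed 4-form $\delta$ on $N^2$. Let $e\in\Omega^4(M)$ be the restriction of
$\delta$ to the diagonal. Up to sign it is the Euler form.

Put
\[ \calR=\bigoplus_{m\ge0}\bigl(\Omega_c^*(N^m)\otimes
   \Lambda(\{1,\dots,m\})\bigr)_{\mathfrak S_m}, \]
and give $\phi\,C=\phi\otimes C$ the degree $|\phi|+q(C)$. Disjoint union makes
$\calR$ a graded commutative algebra. Let $d_0$ be the derivation given by the de
Rham differential and by $d_0t_{ij}=\delta(x_i,x_j)$. For $\alpha\in\Omega^*(M)$ and
$w\in\G$, define
\begin{equation}\label{eq:rho}
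 \rho(\alpha\otimes w)(\phi\,C)=\sum_{\emptyset\ne A\subset V}\pm\, w(C_A)\,
  \bigl(\alpha(x_A)\wedge\phi|_A\bigr)\,C/A .
\end{equation}
Here $\phi|_A$ is the restriction to the partial diagonal $N^{V/A}$, and $x_A$ is the
position of the collapsed vertex. This is a derivation because $w$ vanishes on
disconnected graphs. Put $d=d_0+\rho(1\otimes\mu)$.

Let $\calK=\Omega^*(M)\otimes\G$, where infinite sums with an increasing number of
edges are allowed. Give $\alpha\otimes w$ the homological degree $4-|\alpha|+|w|$.

\begin{Lem}\label{lem:algebra}
We have $d^2=0$ and $[d,\rho(x)]=\rho(d_\calK x)$, where $d_\calK$ is the
differential
\[ d_\calK(\alpha\otimes w)=d\alpha\otimes w\pm\alpha\otimes\partial w
   \pm(e\wedge\alpha)\otimes\nabla w. \]
\end{Lem}

\begin{proof}
The composite $\rho(\alpha\otimes w)\rho(\alpha'\otimes w')$ collapses two subsets in
turn. The terms in which the second subset misses the new vertex cancel in the
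commutator. The other terms add up to
$\pm\rho(\alpha\alpha'\otimes w\bullet w')$. Hence
\[ [\rho(\alpha\otimes w),\rho(\alpha'\otimes w')]
   =\pm\rho(\alpha\alpha'\otimes[w,w']). \]
In $[d_0,\rho(\alpha\otimes w)]$, the terms in which $d_0$ acts on $\phi$ or on an
edge outside $C_A$ cancel. For an edge $ij$ of $C_A$ we have
$\delta(x_i,x_j)|_A=e(x_A)$. Hence
\[ [d_0,\rho(\alpha\otimes w)]=\rho(d\alpha\otimes w)
   \pm\rho(e\alpha\otimes\nabla w). \]
These identities give the formula for $[d,\rho(x)]$. They also give $d^2=0$, since
$d_0^2=0$, $[\mu,\mu]=0$ and $\nabla\mu=0$. Finally $d_\calK^2=0$ because $\rho$ is
injective, as one sees from the term $A=V$ of \eqref{eq:rho}.
\end{proof}

\subsection{Systems of integrals}

Let $B$ be a compact manifold with corners.

\begin{Def}
A \emph{system} on $B$ is a map $T:(\calR,d)\to\Omega^*(B)$ of differential graded
algebras with the following property. For each graph $C$, the map
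$T_C:\phi\mapsto T(\phi\,C)$ is continuous and $\pi$-invariant, and it has bounded
support if $C$ is connected.
\end{Def}

Thus $T_C$ is an $\Omega^*(B)$-valued current on $N^V$. For disconnected $C$ it is
the tensor product of the currents of the components. Let $\calL(B)$ be the graded
space of all families of $\pi$-invariant $\Omega^*(B)$-valued currents with bounded
support, indexed by connected graphs and compatible with relabeling. Let $F^m$ be the
subspace of families that vanish on graphs with fewer than $m$ edges.

For connected $C$, each term of $d(\phi\,C)$ has one or two components. Two
components occur when $d_0$ acts on a separating edge. As for any free algebra whose
differential is linear plus quadratic, these two kinds of terms define a differential
and a bracket on $\calL(B)$, shifted by one. The differential includes that of
$\Omega^*(B)$. The bracket joins two graphs by a new edge, and multiplies the tensor
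product of their currents by $\delta$. It preserves boundedness because $\delta$ has
bounded support. By $d^2=0$, we obtain a differential graded Lie algebra whose
Maurer--Cartan elements are exactly the systems. It is complete for $F^*$, and
$[F^l,F^m]\subset F^{l+m+1}$.

A \emph{marked bundle} over $B$ is a smooth oriented $M$-bundle $E\to B$ with a smooth
map $f:E\to M$ that is an orientation preserving homotopy equivalence on each fiber.
If $g=\infty$, the marking also includes an oriented isomorphism $T^vE\cong f^*TM$,
and we give $T^vE$ the pulled back metric and connection. If $g=3$, we choose any
metric and metric connection on $T^vE$. Let $\widetilde E=f^*N$, and let
$\tilde f:\widetilde E\to N$ be the lift of $f$.

A \emph{propagator} is a 3-form $\kappa$ on $\bC_2(\widetilde E)$ with bounded
support, invariant under $\pi$ and under the exchange, such that
\[ d\kappa=\tilde f^*\delta,\qquad \kappa|_{ST^v\widetilde E}=\eta+c, \]
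where $c$ is pulled back from $E$.

\begin{Lem}\label{lem:propagator}
Let $B_0\subset B$ be a union of faces or of their collars that meets every component
of $B$. A propagator over $B_0$ extends over $B$.
\end{Lem}

\begin{proof}
Consider the $\pi$-invariant forms on $\bC_2(\widetilde E)$ with bounded support
whose restriction to $ST^v\widetilde E$ is pulled back from $E$. By the five lemma,
they compute the compactly supported cohomology of the blow-down
$Q=(\widetilde E\times_B\widetilde E)/\pi$. The first projection $Q\to E$ is a bundle
whose fiber is an oriented contractible 4-manifold without boundary. Therefore
\[ H^4_c(Q,Q|_{B_0})\cong H^0(E,E|_{B_0})=0. \]
Choose an extension $\kappa'$ that satisfies all the conditions except
$d\kappa'=\tilde f^*\delta$. Then $\tilde f^*\delta-d\kappa'$ is a cocycle of the above
complex that vanishes over $B_0$. So it equals $d\theta$, where $\theta$ lies in the
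complex and vanishes over $B_0$. Average $\theta$ over the exchange and add it to
$\kappa'$.
\end{proof}

Write $\kappa_C$ for the product of the forms $\kappa(x_i,x_j)$ over the edges of $C$.

\begin{Lem}\label{lem:system}
The fiber integrals
$T(\phi\,C)=\int_{\bC_V(\widetilde E)}\tilde f^*\phi\wedge\kappa_C$ form a system.
\end{Lem}

\begin{proof}
The map $\tilde f$ is proper, so the integrands have compact support. The currents
are $\pi$-invariant, and they are multiplicative by Fubini's theorem. If $C$ is
connected, then $T_C$ has bounded support because $\kappa$ does.

It remains to apply Stokes' theorem for connected $C$. The differential of the
integrand gives $T\circ d_0$. On the face of $A$, expand the product of the forms
$\eta+c$ over the edges of $C_A$. Each term is $\eta_\gamma$, for a subgraph
$\gamma\subset C_A$, times a form pulled back from $\bC_{V/A}(\widetilde E)$. By
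Lemma~\ref{lem:hidden} the faces with $|A|\ge3$ contribute nothing. The face of
$\{i,j\}$ contributes $\pm T(\phi|_{\{i,j\}}\,C/\{i,j\})$ if $ij$ is an edge, and zero
otherwise. These terms add up to $T\circ\rho(1\otimes\mu)$, provided that the sign of
$\mu$ is chosen to match the boundary orientation. We make this choice.
\end{proof}

Let $T_0$ be the system over a point given by $E=M$ and $\kappa=\kappa_M$. We use the
same symbol for its pullback to any $B$.

\subsection{Deformations of the standard system}

Let $\calT$ be $\calL(\mathrm{pt})$ with the differential twisted by $T_0$. An element
$\xi\in\calT$ extends uniquely to a continuous derivation $\calR\to\R$ over $T_0$, and
its differential is $\pm\,\xi\circ d$. We give $\xi$ homological degree $n$ if it
lowers degrees by $n$. By Lemma~\ref{lem:algebra},
\[ a:\calK\to\calT,\qquad a(x)=T_0\circ\rho(x), \]
is a chain map.

\begin{Prop}\label{prop:assembly}
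The map $a$ is a quasi-isomorphism.
\end{Prop}

\begin{proof}
Filter both complexes by the number of edges. The filtrations are complete and $a$
preserves them, so it suffices to consider the associated graded map.

The operators $\partial$ and $\nabla$ raise the filtration. So the graded pieces of
$\calK$ are built from one copy of the de Rham complex of $M$ for each connected graph
$C$. Every term of $d(\phi\,C)$ other than $(d\phi)\,C$ has fewer edges than $C$. So
the graded pieces of $\calT$ are built from the complexes of compactly supported
currents on $N^V/\pi$. On both sides one takes the part on which $\mathrm{Aut}\,C$
acts by the sign of the permutation of the edges.

Suppose that $w$ is supported on graphs with $m$ edges, and that $C$ is connected with
$m$ edges. Then only $A=V$ contributes to \eqref{eq:rho}, and
\[ a(\alpha\otimes w)(\phi\,C)=\pm\, w(C)\int_N\alpha\wedge\phi|_V. \]
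Thus the graded map regards $\alpha$ as a current on $M$ and pushes it forward along
the diagonal $M\to N^V/\pi$. Since $N$ is contractible, this diagonal is a homotopy
equivalence.
\end{proof}

By (G1), the quotient $\calK/(\Omega^*(M)\otimes\GC)$ has homology only in degrees
$\le1$, as one sees by filtering by the degree of forms. By (G2), the maps $\tr_k$
define a chain map from $\Omega^*(M)\otimes\GC$ to $\Omega^*(M)\otimes\calA_k$ with
the de Rham differential. With Poincar\'e duality we obtain, for $n\ge2$, a map
\begin{equation}\label{eq:tr}
 \tr:H_n(\calT)\cong H_n(\calK)\cong H_n(\Omega^*(M)\otimes\GC)\to
 \bigoplus_{i=0}^3H_i(M)\otimes\calA_{n-i}.
\end{equation}

We say that a sequence in $\calL(B)$ \emph{converges} if, for each $C$, the supports
stay in one bounded set and the values on each test form converge in the $C^\infty$
topology. By the Banach--Steinhaus theorem, tensor products of convergent sequences of
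currents converge. Hence so do brackets.

\begin{Lem}\label{lem:closed}
If a sequence of homologous cycles of $\calT$ converges, then its limit lies in the
same homology class.
\end{Lem}

\begin{proof}
The complex $\calT/F^m$ is the continuous dual of a complex built from the smooth
forms on finitely many manifolds $N^V/\pi$. On the graded pieces, the homology is
finite dimensional and is perfectly paired with the cohomology, by de Rham's theorem.
By the five lemma the same holds for $\calT/F^m$. So the class of a cycle in
$H_*(\calT/F^m)$ is determined by its values on smooth cocycles, and these pass to the
limit. Finite dimensionality also gives $H_*(\calT)=\varprojlim H_*(\calT/F^m)$.
\end{proof}

\subsection{Definition of the invariant}

\begin{Lem}\label{lem:log}
Let $X$ be a compact manifold, and let $T$ be a system on $X\times I$ that equals
$T_0$ near $X\times\partial I$. There is an element $\log T\in\calL(X)$ that lowers
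degrees by one, is closed for the differential twisted by $T_0$, and has the following
properties.
\begin{enumerate}
\item $T\mapsto\log T$ commutes with limits and with restriction to $\partial X$.
\item If $T=T_0+\nu\wedge\xi$, where $\xi\in\calL(X)$ and $\nu$ is a 1-form on $I$
with integral $1$, then $\log T=\xi$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $d'$ be the twisted differential, and write $T=T_0+u_s+ds\wedge b_s$ for $s\in I$.
The $ds$-component of the Maurer--Cartan equation is
$\partial_su_s=\pm(d'b_s+[u_s,b_s])$. This says that $u_s$ is the image of $0$ under
the gauge transformation obtained by integrating $b$ from $0$ to $s$ (see \cite{GM}).
Write the gauge transformation at $s=1$ as $\exp(\pm\xi)$, where
$\xi=\int_0^1b_s\,ds+\cdots$ is the Magnus series. The omitted terms are iterated
integrals of brackets of the $b_s$, and only finitely many are nonzero modulo each
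$F^m$. Since $u_1=0$, the formula for the gauge action gives
\[ \frac{\exp(\pm\mathrm{ad}\,\xi)-1}{\mathrm{ad}\,\xi}\,(d'\xi)=0. \]
The operator on the left is invertible, so $d'\xi=0$. Put $\log T=\xi$. Property (1)
is clear from the series. In (2), all the $b_s$ commute.
\end{proof}

If $X$ is closed and oriented of dimension $n-1$, put
\[ [T]=\Bigl[\int_X\log T\Bigr]\in H_n(\calT). \]
By Stokes' theorem, $[T]$ is a bordism invariant of the pair $(X,T)$.

Let $\calD$ be the homotopy fiber over the identity of
\[ \Diff(M)\to\mathrm{Map}(M,M)\quad(g=3),\qquad
   \Diff(M)\to\mathrm{Bun}(TM,TM)\quad(g=\infty), \]
where $\mathrm{Bun}$ denotes bundle maps that are isomorphisms on fibers. By the
clutching construction, homotopy classes of maps $X\to\calD$ correspond to marked
bundles over $X\times I$ that are identified with the product near
$X\times\partial I$. Choose a connection and a propagator that are standard there, and
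let $T$ be the resulting system. Connections extend over a bordism, and so do
propagators by Lemma~\ref{lem:propagator}. This proves the following.

\begin{Thm}\label{thm:invariant}
For $n\ge2$, the formula $Z=\tr[T]$ defines a homomorphism
\[ Z:\Omega^{SO}_{n-1}(\calD)\to\bigoplus_{i=0}^3H_i(M)\otimes\calA_{n-i} \]
that does not depend on the choices of connections and propagators over $X\times I$.
\end{Thm}

From now on we take $g=3$ if $n=2,3$, and $g=\infty$ if $n\ge4$.

\begin{Lem}\label{lem:marking}
The map $\pi_{n-1}\calD\to\pi_{n-1}\Diff(M)$ has finite kernel.
\end{Lem}

\begin{proof}
Since $M$ is aspherical, $\pi_n\mathrm{Map}(M,M)=0$ for $n\ge2$. This settles the case
$g=3$. It also shows that $\pi_n\mathrm{Bun}(TM,TM)$ is the $n$-th homotopy group of
the gauge group of $TM$. For $n\ge4$ this group is finite, because $\pi_jSO_4$ is
finite for all $j\ge4$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
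\section{Cycles associated to graphs and homology classes}\label{s:cycles}

We construct cycles in $\calD$ by moving a disk bundle along a cycle in $M$. We then
state the value of $Z$ on them and deduce Theorem~\ref{thm:main}.

\subsection{Framed disk bundles}\label{ss:disk}

Let $k\ge2$. We represent a class in $\pi_kB\Diff(D^4,\partial)$ by an $\R^4$-bundle
$P\to I^k$ that is trivialized outside the unit disk and near $\partial I^k$. For
$r\ge1$, let $P_r\subset P$ be the subbundle of disks of radius $r$. Choose a smooth
map $h:P\to\R^4$ that extends the trivialization and satisfies $h(P_1)\subset D^4$.
After passing to a multiple of the class, we may assume that $T^vP$ has a framing
extending the standard one, since $\pi_{k+3}SO_4$ is finite.

Let $\bC_V(P,\infty)$ be the fiberwise compactified configuration space. It has an
additional face $\bC_{V-A}(P,\infty)\times\bS_{A\sqcup\{0\}}$ for each nonempty set
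$A$ of points going to infinity. Let $\omega$ be a closed exchange invariant 3-form on
$\bC_2(P,\infty)$ that equals the pullback of the unit volume form of $S^3$ under the
Gauss map on the fiberwise boundary and near $\partial I^k$. By definition, $Z_k(P)$
is $\tr_k$ of the function
\[ C\longmapsto\int_{I^k}\int_{\bC_V(P,\infty)}\omega_C . \]
We use Watanabe's theorem \cite[Theorem~1.1]{Wa18} in the de Rham form proved in
\cite{Wa21}: \emph{the values $Z_k(P)$ on framed bundles span $\calA_k$.}

\subsection{Insertion along a cycle}\label{ss:insertion}

Let $M$ be closed, with its metric scaled so that the injectivity radius exceeds 2.
Let $Y$ be a closed connected oriented manifold of dimension $i\le3$. Suppose given a
smooth map from $Y$ to the oriented orthonormal frame bundle $\Fr(M)$, covering
$p:Y\to M$. The exponential map gives charts $\iota_y:D^4\to M$ centered at $p(y)$.

For $0<\ve\le1/4$, define a bundle $E^\ve$ over $Y\times I^k$ by replacing
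$\iota_y(D^4)$ with $P_{1/\ve}$, glued by $x\mapsto\iota_y(\ve x)$. Let $f$ be
$\iota_y(\ve h)$ on the new part and the identity elsewhere. The framing of $P$ and
the derivative of $x\mapsto\iota_y(\ve x)$ give an isomorphism $T^vE^\ve\cong f^*TM$.
We use the pulled back connection for both values of $g$.

This marked bundle is a product near $Y\times\partial I^k$. It therefore defines a map
\[ \sigma_{Y,P}:Y\times S^{k-1}\to Y_+\wedge S^{k-1}\to\calD, \]
whose homotopy class does not depend on $\ve$. Put $n=i+k$.

\begin{Thm}[Proof in \S\ref{s:computation}]\label{thm:value}
With a sign that depends only on $i$ and $k$,
\[ Z(\sigma_{Y,P})\equiv\pm\, p_*[Y]\otimes Z_k(P)
   \quad\text{modulo }\bigoplus_{j<i}H_j(M)\otimes\calA_{n-j}. \]
\end{Thm}

\subsection{Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:value}}
\label{ss:mainproof}

First let $M$ be closed. By Lemma~\ref{lem:marking}, $\pi_{n-1}\calD\otimes\R$ is a
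subspace of $\pi_nB\Diff(M)\otimes\R$. Define $Z_n^M$ to be $\pm Z$ on this subspace,
and extend it linearly to the whole space. For a suitable sign, property (2) is the
case of Theorem~\ref{thm:value} in which $Y$ is a point.

Since $SO_4$ has no rational homology in degrees 1 and 2, the map
$H_i(\Fr(M))\to H_i(M)$ is onto for $i\le3$. So the classes $p_*[Y]$ span $H_i(M)$.
By Watanabe's theorem, Theorem~\ref{thm:value} and induction on $i$, the values
$Z(\sigma_{Y,P})$ span the target of $Z^M_n$.

Since $\dim Y\le3$, the reduced rational bordism of $Y_+\wedge S^{k-1}$ in degree
$n-1$ equals its reduced rational homology. This consists of spherical classes,
because the space is a suspension. Moreover $Y\times S^{k-1}$ and $S^{n-1}$ both
bound. So a nonzero multiple of $\sigma_{Y,P}$ is bordant to a composite
$S^{n-1}\to Y_+\wedge S^{k-1}\to\calD$. The induced map to $\Homeo(M)$ factors through
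$Y_+\wedge\Homeo(D^4,\partial)$, which is contractible by the Alexander trick. This
proves (1).

Now let $\partial M\ne\emptyset$. Davis' reflection group trick \cite[\S11.1]{Da}
gives a closed oriented aspherical manifold $M'$ that contains $M$ and admits a
retraction $r:M'\to M$. It is a PL 4-manifold, so it has a smooth structure compatible
with that of $M$. Define $Z^M_n$ as the composite of extension by the identity,
$Z^{M'}_n$ and $r_*$. The argument above, applied to cycles $Y\to\Fr(\Int M)$, proves
(1) and (2). \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Computation of the invariant}\label{s:computation}

We prove Theorem~\ref{thm:value} by letting $\ve$ tend to zero. In the limit, the
integrals over $E^\ve$ split into integrals over $P$ and integrals over $N$. The
result is then recognized as a value of the map $a$. We shall use several times that
$p^*e=0$, which holds because $\dim Y\le3$.

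\subsection{An adapted propagator}

The map $\tilde f$ separates any two points of a fiber of $\widetilde E^\ve$ that do
not both lie in one lift of $P_1$. So $\tilde f^*\kappa_M$ is defined on such pairs.

\begin{Lem}\label{lem:adapted}
There are propagators $\kappa^\ve$ for $E^\ve$, with $c=0$ and standard near
$Y\times\partial I^k$, that have the following properties.
\begin{enumerate}
\item $\kappa^\ve=\tilde f^*\kappa_M$ on pairs that do not both lie in one lift of
$P_2$.
\item On $Y\times\bC_2(P_3)$, the form $\kappa^\ve$ extends smoothly to $\ve=0$.
\end{enumerate}
\end{Lem}

\begin{proof}
The map $(x,x')\mapsto(\iota_y(\ve x),\iota_y(\ve x'))$ on blown-up configuration
spaces extends smoothly to $\ve=0$. So the form prescribed by (1), the form $\eta$ on
the diagonal face, and the form $\tilde f^*\delta$ are all smooth over the base
$[0,1/4]\times Y\times I^k$. We must extend the prescribed primitive of
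$\tilde f^*\delta$ over a bundle whose fiber $F$ is the compactified space of two
points in a 4-disk. The obstruction is a class of degree 4, relative to the fiberwise
boundary and to a neighborhood of $\partial I^k$. By Lefschetz duality,
$H^j(F,\partial F)\cong H_{8-j}(S^3)$ vanishes for $j<5$. So the obstruction is zero.
Average the extension over the exchange.
\end{proof}

Let $\omega=\kappa^0$. It is closed, since $d\omega=p^*e=0$. Outside $\bC_2(P_2)$ it
is the pullback of the angular form on $p^*STM=Y\times S^3$ by the direction of
$h(x')-h(x)$. We extend it to $Y\times\bC_2(P,\infty)$ by this formula. Over each
point of $Y$ it is a form as in \S\ref{ss:disk}. Put
\[ z(C)=\int_{\bC_V(P,\infty)}\omega_C\in\Omega^{q(C)}(Y\times I^k). \]
This is multiplicative under disjoint union. For nonempty $C$ it vanishes near
$Y\times\partial I^k$, where the integrand is pulled back from the quotient by
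translations.

Apply Stokes' theorem and Lemma~\ref{lem:hidden}(a). The only faces that contribute
are those where the two ends of an edge collide, and those where a single univalent
vertex goes to infinity. For a univalent vertex these two spheres carry opposite
boundary orientations. So we obtain the two sums of \eqref{eq:partial}. In other
words, the restriction of $z$ to connected graphs is a cocycle of
$\Omega^*(Y\times I^k)\otimes\G$ for the differential $d\pm\partial$.

\subsection{Systems with a point insertion}

More generally, let $B$ be a compact manifold with corners and with a smooth map to
$Y$. Let $u\in\Omega^*(B)\otimes\G$ be a cocycle with $u(C)\in\Omega^{q(C)}(B)$.
Extend $u$ multiplicatively to all graphs, with $u(\emptyset)=1$. Locally on $B$, the
lifts of $p$ to $N$ form a discrete set $L$ of smooth maps.

A \emph{placement} of $V$ is a map $\ell:A\to L$ defined on a subset $A\subset V$,
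possibly empty. For a graph $C$ on $V$, let $C_\ell$ be the graph on $A$ formed by the
edges whose ends have the same image under $\ell$. Let $C^\ell$ be the product of the
other edges. Put
\begin{equation}\label{eq:Tu}
 T^u(\phi\,C)=\sum_\ell\pm\, u(C_\ell)\wedge\int\phi\wedge(\kappa_M)_{C^\ell}.
\end{equation}
In the integral, the vertices of $A$ sit at the points given by $\ell$. The other
vertices, which we call free, range over the completed configuration space of the
complement of these points in $N$. The sum is finite because $\phi$ has compact
support. The empty placement contributes $T_0$.

\begin{Lem}\label{lem:Tu}
$T^u$ is a system.
\end{Lem}

\begin{proof}
Invariance, multiplicativity and the support condition are clear. By Stokes' theorem
and Lemma~\ref{lem:hidden}(a), the differential of \eqref{eq:Tu} has five kinds of
terms:
\begin{enumerate}
\item[(i)] the differential of the integrand;
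\item[(ii)] collisions of two free vertices joined by an edge;
\item[(iii)] collisions of a free vertex with a point of $\ell(A)$ to which it is
joined by exactly one edge;
\item[(iv)] the terms of $du(C_\ell)$ that contract an edge;
\item[(v)] the terms of $du(C_\ell)$ that delete a univalent vertex.
\end{enumerate}
The terms (i) give $T^u\circ d_0$, since $\delta$ restricts to $p^*e=0$ on an edge of
$C_\ell$. The terms (ii) and (iv) give $T^u\circ\rho(1\otimes\mu)$, according to
whether the contracted vertex is free or placed. A term (iii) for a free vertex $v$
equals, up to sign, the term (v) for the placement extended to $v$. The former has the
sign of an edge contraction. By \eqref{eq:partial} the latter has the opposite sign.
So these terms cancel.
\end{proof}

\subsection{The limit}

Let $T^\ve$ be the system defined by $\kappa^\ve$.

\begin{Lem}\label{lem:limit}
As $\ve\to0$, the systems $T^\ve$ converge to $T^z$.
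\end{Lem}

\begin{proof}
The supports are uniformly bounded by Lemma~\ref{lem:adapted}(1). We may work over a
small open subset of the base. By a partition of unity, we may assume that $\phi$ is
supported near one point $(a_v)\in N^V$. Group the vertices according to the value of
$a_v$. For small $\ve$, an edge between different groups contributes the pullback
under $\tilde f$ of a fixed smooth form, which we absorb into $\phi$. Both $T^\ve$ and
$T^z$ are then tensor products over the groups. So we may assume that all the $a_v$
are equal. If this point is away from $L$, both sides equal $T_0$ for small $\ve$.
Otherwise we may assume that $\phi$ is supported where every point lies in one lift of
$\iota_y(\frac12D^4)$. The integral is then taken over configurations in $P$.

Add an auxiliary point $o=(1/\ve,0,0,0)$. Let $\calW\subset\bC_{V\sqcup\{o\}}(P,\infty)$
be the closure of the set of configurations obtained for $0<\ve\le1/4$. It is a
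submanifold with corners, because the direction of $o$ is a submersion to $S^3$ on
every stratum. On the support of the integrand all other points lie in $P_{1/(2\ve)}$,
so none of them meets $o$.

We claim that the integrand is smooth on $Y\times\calW$. Near a corner, the points go
to infinity in successive groups, with boundary coordinates $r_1,\dots,r_l$. A point
of the $j$-th group is $(r_1\cdots r_j)^{-1}$ times a smooth nonvanishing vector, and
$o$ belongs to the last group. Likewise the difference of two points is a Laurent
monomial in the boundary coordinates times a smooth nonvanishing vector. Hence $\ve$
is $r_1\cdots r_l$ times a positive smooth function, and the points $\ve h(x_v)$ are
smooth. So are the maps to $\bC_2(\R^4)$ defined by the pairs
$(\ve h(x_v),\ve h(x_{v'}))$, when $x_v,x_{v'}$ do not both lie in $P_1$. The
remaining pairs are covered by Lemma~\ref{lem:adapted}(2). This proves the claim.

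The value $T^\ve(\phi\,C)$ is the integral of this smooth form over a level set of
$\ve$. By Stokes' theorem, it differs from the integral over the faces $\{\ve=0\}$ by
integrals of smooth forms over sets whose volumes tend to zero. In a local
trivialization over the base, the same applies to all derivatives along the base.

The faces $\{\ve=0\}$ are indexed by the set $A\subset V$ of points that stay finite.
The face of $A$ is the product of $\bC_A(P,\infty)$ with the completed space of
positions $\ve x_v\in\R^4-\{0\}$ for $v\notin A$. On it, the edges within $A$ carry
$\omega$. The other edges carry $\kappa_M$, with the vertices of $A$ placed at the
center of the chart. So this face gives the term of \eqref{eq:Tu} that places $A$ at
this center.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:value}}

All the systems under consideration equal $T_0$ near $Y\times\partial I^k$. We regard
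them as systems on $X\times I$, where $X=Y\times S^{k-1}$. The class $[T^\ve]$ does
not depend on $\ve$. By Lemmas~\ref{lem:limit}, \ref{lem:log}(1) and \ref{lem:closed},
it equals $[T^z]$.

Put $\zeta=\int_{I^k}z$. This is a cocycle of $\Omega^*(Y)\otimes\G$. Let $\nu_k$ be a
product of $k$ bump 1-forms with integral 1 on $I^k$. By the Poincar\'e lemma with
compact supports, $\nu_k\wedge\zeta-z$ is the coboundary of an element $z'$ that
vanishes near $Y\times\partial I^k$. Add to $z$ the coboundary of $tz'$, where
$t\in I$. This gives a cocycle on $Y\times I^k\times I$ that joins $z$ to
$\nu_k\wedge\zeta$. By Lemma~\ref{lem:Tu} and bordism invariance,
$[T^z]=[T^{\nu_k\wedge\zeta}]$.

Since $\nu_k\wedge\nu_k=0$, a nonempty placement contributes to $T^{\nu_k\wedge\zeta}$
only if $C_\ell$ is connected. In particular $\ell$ is then constant. So
$T^{\nu_k\wedge\zeta}=T_0+\nu_k\wedge\xi$, where
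\[ \xi(\phi\,C)=\sum_{\tilde p\in L}\ \sum_{\emptyset\ne A\subset V}\pm\,
   \zeta(C_A)\wedge\int_{x_A=\tilde p}\phi|_A\wedge(\kappa_M)_{C/A}. \]
Lemma~\ref{lem:log}(2) gives $[T^\ve]=\pm[\int_Y\xi]$.

Compare this with the formula for $a(\alpha\otimes w)$ given by \eqref{eq:rho}. There
we may integrate first along the fibers of $x_A:\bC_{V/A}(N)\to N$. This yields a
smooth compactly supported form on $N$, which is then paired with $\alpha$. So $a$
extends by continuity to a chain map on the complex obtained from $\calK$ by replacing
forms on $M$ with currents. This replacement does not change the homology. For the
extended map we have
\[ \int_Y\xi=\pm\,a(p_*\zeta), \]
where $p_*$ is the pushforward of currents.

By (G1), $\zeta$ is cohomologous to its restriction to $\Omega^*(Y)\otimes\GC$. The
map $p_*$ is a chain map because $p^*e=0$. So \eqref{eq:tr} gives
\[ Z(\sigma_{Y,P})=\sum_{j=0}^i\pm\, p_*\bigl([\tr_{k+j}\zeta]\cap[Y]\bigr),\qquad
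   [\tr_{k+j}\zeta]\in H^j(Y)\otimes\calA_{k+j}. \]
The class with $j=0$ is $Z_k(P)$ by definition. The terms with $j>0$ lie in
$H_{i-j}(M)\otimes\calA_{k+j}$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Vanishing of the cycles}\label{s:vanishing}

We prove Theorem~\ref{thm:vanishing}. We single out one vertex of $\Gamma$ and regard
its surgery as a loop of embeddings of a handlebody that contains all the other
vertices. In $M$ this loop turns out to be rationally null-homologous.

\subsection{Watanabe's bundles}

We recall what we need from \cite[\S4]{Wa18}. Let $\Gamma$ have $2k$ vertices, where
$k\ge2$. It determines disjoint handlebodies $V_1,\dots,V_{2k}\subset\Int D^4$, each
with three leaves. The two leaves that belong to an edge form a Hopf link
$S^1\sqcup S^2$ in a small ball. There are pointed $(V_j,\partial)$-bundles
$\widetilde V_j\to K_j$, where $K_j=S^0$ for $k$ of the vertices (type I) and
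$K_j=S^1$ for the others (type II). Inserting them gives a $(D^4,\partial)$-bundle
over $B_\Gamma=\prod_jK_j$.
\begin{enumerate}
\item[(W1)] If a thickened spanning disk is attached along one leaf of $V_j$, then
$\widetilde V_j$ becomes trivial relative to the boundary.
\item[(W2)] For type II, attaching all three spanning disks gives a ball $U$, in which
$V_j$ is the exterior of the trivial string link $D^2\sqcup D^1\sqcup D^1$. The bundle
$\widetilde V_j$ is the exterior of a loop of framed string links in which $D^2$ does
not move.
\item[(W3)] $\Psi(\Gamma)$ is the rational homotopy class whose Hurewicz image in
$H_k(B\Diff(D^4,\partial);\Q)$ is the image of $[B_\Gamma]$. Here $[S^0]$ is the
difference of the two points.
\end{enumerate}
We also use the Milnor--Moore theorem \cite[Appendix]{MM}. For a connected homotopy
associative $H$-space, it says that the rational Hurewicz map is an isomorphism onto
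the primitive elements. It applies to $B\Diff(T\times I,\partial)$ for any compact
3-manifold $T$, with the product given by stacking.

\subsection{Separating one vertex}

Suppose that $\Gamma$ has no cut vertex, and number the vertices so that $V_{2k}$ is
of type II. Let $U\supset V_{2k}$ be the ball of (W2). From $D^4-\Int U$, remove a
collar of $\partial D^4$ and a thin neighborhood of an arc from $\partial D^4$ to
$\partial U\cap V_{2k}$. Choose the arc to avoid the other handlebodies and their
spanning disks. What remains is a ball $U'$. Let $W$ be the union of $U'$ with the
three tubes around the string link in $U$. Then
\[ W\cong(S^2\times D^2)\,\natural\,(S^1\times D^3)\,\natural\,(S^1\times D^3), \]
so $W$ has the form $T\times I$. Its interior contains $V_1,\dots,V_{2k-1}$. It also
contains the spanning disks of the leaves that belong to edges not incident to the
last vertex. Surgery on these handlebodies gives a map
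\[ B'=K_1\times\dots\times K_{2k-1}\to B\Diff(W,\partial). \]

\begin{Lem}\label{lem:spherical}
A nonzero multiple of the image of $[B']$ in $H_{k-1}(B\Diff(W,\partial);\Q)$ is
represented by a based map $u:S^{k-1}\to B\Diff(W,\partial)$.
\end{Lem}

\begin{proof}
We first show, following \cite{Wa18}, that the bundle is trivial on each face of $B'$
where one coordinate $j$ is at the base point. On this face no surgery is done on
$V_j$. The graph obtained from $\Gamma$ by deleting the last vertex is connected.
Order its vertices, starting from $j$, so that each later vertex is adjacent to an
earlier one. Once the earlier surgeries have been removed, the next handlebody has a
leaf whose spanning disk lies in $W$ and misses the remaining handlebodies. By (W1)
its surgery can be removed too. Every component of $B'$ meets such a face, since
$k\ge2$. So this argument also shows that all the fibers are diffeomorphic to $W$
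relative to the boundary.

For $J\subset\{1,\dots,2k-1\}$, let $x_J$ be the image of the product of the classes
$[K_j]$ with $j\in J$. We have shown that $x_J=0$ for every nonempty proper subset
$J$. The coproduct of the image of $[B']$ is a signed sum of terms $x_J\otimes x_{J'}$.
Here $J\cup J'$ is the whole set, and $J\cap J'$ contains only vertices of type I.
There is a vertex of type II, so $J$ and $J'$ cannot both be the whole set. Hence the
class is primitive, and the Milnor--Moore theorem applies.
\end{proof}

An embedding $\iota:W\to\Int M$ gives a point $\iota_*u$ of
$\Omega^{k-1}B\Diff(M,\partial)$, which depends continuously on $\iota$. Every
component of this loop space has fundamental group $\pi_kB\Diff(M,\partial)$. So we
obtain a homomorphism
\[ \Phi_M:\pi_1\Emb(W,\Int M)\to\pi_kB\Diff(M,\partial), \]
which is natural for the inclusion $D^4\subset M$.

By (W2), the surgery on $V_{2k}$ determines a loop $\beta$ of embeddings
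$W\to\Int D^4$ in which only the two 1-handles move. Watanabe's bundle over
$B_\Gamma=B'\times S^1$ is obtained by inserting the bundle over $B'$ along this loop.
By Lemma~\ref{lem:spherical}, the Hurewicz image of $\Phi_{D^4}(\beta)$ is a nonzero
multiple of the image of $[B_\Gamma]$. Hence, by (W3) and the Milnor--Moore theorem,
\begin{equation}\label{eq:Phi}
 \Phi_{D^4}(\beta)\text{ is a nonzero rational multiple of }\Psi(\Gamma).
\end{equation}

\subsection{Loops of arcs}

Let $X$ be a compact connected oriented 4-manifold with boundary. Let $\calI$ be a
component of the space of framed immersions of finitely many arcs $c_1,\dots,c_r$ into
$X$, fixed near their distinct endpoints in $\partial X$. Let $\calE\subset\calI$ be
the subspace of embeddings. By general position, $\calE$ is connected.

\begin{Lem}[cf.\ \cite{KT}]\label{lem:arcs}
Suppose that the values of $\lambda_X$ span $\Q[\pi_1X]$. Then every loop in $\calE$
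that is null-homotopic in $\calI$ is zero in $H_1(\calE;\Q)$.
\end{Lem}

\begin{proof}
Let $\Sigma\subset\calI$ be the set of immersions with exactly one double point, at
which the two tangent lines are distinct. Order the two branches by their position in
the source. Then $\Sigma$ is a cooriented submanifold of codimension 2. A generic disk
in $\calI$ lies in $\calE\cup\Sigma$ and is transverse to $\Sigma$. So the given loop
is homologous in $\calE$ to a signed sum of meridians of $\Sigma$. We show that every
meridian is rationally null-homologous.

Join the initial points of the arcs to a base point of $X$. A double point between
$c_i$ and $c_j$ determines an element $h\in\pi_1X$: follow $c_i$ to the first branch,
and return from the second branch along $c_j$. We claim that $(i,j,h)$ determines the
component of $\Sigma$. Every point of $\Sigma$ is obtained from a framed embedding by
pushing a finger along a path from one branch to the other. Since $\calE$ is connected,
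isotopy extension lets us use one fixed embedding. The arcs have codimension 3, so
paths that give the same $h$ are isotopic in their complement. This proves the claim.
Taking meridians now defines linear maps
\[ m_{ij}:\Q[\pi_1X]\to H_1(\calE;\Q)\qquad(i\le j). \]

Choose disjoint short subarcs $J\subset c_i$ and $J'\subset c_j$ of the fixed
embedding, and let $a,b\in\pi_2X$. Let $J_s$ be a generic loop of positions of $J$,
relative to its ends, that sweeps out $2a$. Let $J'_t$ be a generic loop of positions
of $J'$ that sweeps out $2b$. We base these spheres along the arcs. Both are loops of
framed arcs, since $w_2(2a)=w_2(2b)=0$. By general position, each is a loop in $\calE$
when the rest of the arcs is kept fixed.

Running the two loops independently gives a square in $\calI$ whose boundary is their
commutator in $\calE$. The square meets $\Sigma$ exactly where $J_s$ meets $J'_t$.
These are the intersection points of the two spheres. Up to an overall sign, their
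signs and group elements are those that define $\lambda_X(2a,2b)$. Therefore
\[ m_{ij}(\lambda_X(2a,2b))=0. \]
By hypothesis, $m_{ij}=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:vanishing}}

Let $W_0\subset W$ be the union of $U'$ with the tube around $D^2$, and put
$X=M-\Int W_0$. The span of the values of $\lambda_X$ is a two-sided ideal of
$\Q[\pi_1X]$. Since $X$ contains $M-\Int D^4$, this ideal contains the images of the
values of $\lambda_M$, and hence contains 1. So Lemma~\ref{lem:arcs} applies to $X$.

The loop $\beta$ is obtained by thickening a loop of two framed arcs. These stay in
the exterior of $D^2$ in $U$, which is a copy of $S^1\times D^3$ inside $X$. By the
Smale--Hirsch theorem, the fundamental group of the space of framed immersions of one
arc into $S^1\times D^3$ is $\pi_2(S^1\times D^3\times SO_4)=0$. So our loop of arcs
is null-homotopic through framed immersions. By Lemma~\ref{lem:arcs}, $\beta$ is zero
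in $H_1(\Emb(W,\Int M);\Q)$.

The target of $\Phi_M$ is abelian, so $\Phi_M(\beta)$ has finite order. By
\eqref{eq:Phi} and naturality, $\Psi(\Gamma)$ maps to zero in
$\pi_kB\Diff(M,\partial)\otimes\Q$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
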